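# Potential automorphy without self-duality, and rigidity of automorphic Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove potential automorphy for potentially diagonalizable Galois representations of CM fields, in every regular weight and with no self-duality hypothesis. It follows that the L-function of every regular pure compatible system over a CM field is meromorphic. It also follows that, for every regular algebraic cuspidal representation of $\mathrm{GL}_n$ over a CM field and a density one set of primes $p$, the associated $p$-adic Galois representations are irreducible, satisfy local-global compatibility including monodromy, and have vanishing adjoint Bloch–Kato Selmer group.

## 1. Introduction

CM fields include totally real fields, and RAC means regular algebraic cuspidal. Let $F$ be a CM field, $\pi$ a RAC representation of $\mathrm{GL}_n(\mathbb A_F)$, and $\iota:\overline{\mathbb Q}_p\cong\mathbb C$. Let $r_\iota(\pi)$ be the Galois representation of [HLTT, Sch]. A'Campo [A] proved that $r_\iota(\pi)$ is rigid, assuming large residual image and generic local Weil–Deligne representations. These assumptions are tied to two open problems: irreducibility, and local-global compatibility for the monodromy operator. We settle all three questions for a density one set of primes, with no hypothesis on $\pi$.

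**Theorem A.** *Let $F$ be a CM field and $\pi$ a RAC representation of $\mathrm{GL}_n(\mathbb A_F)$. For all $p$ in a set of Dirichlet density one, and all $\iota$:*

1. *$r_\iota(\pi)$ is irreducible;*
2. *$\mathrm{WD}(r_\iota(\pi)|_{G_{F_v}})^{F\text{-ss}}\cong\iota^{-1}\mathrm{rec}(\pi_v\otimes|\det|^{(1-n)/2})$ for every finite place $v$;*
3. *$H^1_f(F,\operatorname{ad}r_\iota(\pi))=0$.*

Given (2), the groups $H^1_f$ and $H^1_g$ agree, so (3) is rigidity in the sense of [A].

**Theorem B.** *Let $\mathcal R$ be a regular, pure, weakly compatible system [BLGGT, §5.1] over a CM field $F$. Over some finite Galois CM extension of $F$, it is a direct sum of systems attached to RAC representations. Its L-functions continue meromorphically to $\mathbb C$ and, suitably completed, satisfy a functional equation.*

Both follow from a potential automorphy theorem. Consider these conditions on a continuous $\rho:G_F\to\mathrm{GL}_n(\overline{\mathbb Q}_p)$ that is unramified almost everywhere.

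* **(i)** At each $v\mid p$, $\rho$ is potentially diagonalizable [BLGGT, §1.4], with distinct $\tau$-Hodge–Tate weights for each $\tau$.
* **(ii)** $p\ge 2n+2$, and $\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible.
* **(iii)** There is a prime $\ell\neq p$, split completely in $F$, such that for each $v\mid\ell$, $\bar\rho$ is unramified at $v$ and no eigenvalues $\alpha,\beta$ of $\bar\rho(\mathrm{Frob}_v)$, equal or not, satisfy $\alpha=\ell\beta$.

Condition (iii) is the decomposed genericity of [ACC], with $\ell\not\equiv1\bmod p$. A Weil–Deligne representation $D$ is *generic* if $\operatorname{Hom}(D,D(1))=0$.

**Theorem C.** *Let $\rho$ satisfy (i)–(iii), and let $H$ be a number field. There is a CM field $L$, Galois over $\mathbb Q$ and linearly disjoint from $H$, such that $\rho|_{G_{FL}}\cong r_\iota(\Pi)$ with $\Pi$ RAC. One $L$ can be chosen for finitely many such $\rho$. Moreover $\mathrm{WD}(\rho|_{G_{F_v}})^{F\text{-ss}}$ is generic for all finite $v$, and $H^1_f(F,\operatorname{ad}\rho)=0$.*

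The main work is a lifting theorem that changes both the weight and the component at $p$.

**Theorem D.** *Let $\rho$ satisfy (i)–(iii). Suppose $\bar\rho\cong\overline{r_\iota(\pi)}$, where $\pi$ is RAC of any weight and $r_\iota(\pi)$ is ordinary at all $v\mid p$. Then $\rho\cong r_\iota(\Pi)$ with $\Pi$ RAC, all $\mathrm{WD}(\rho|_{G_{F_v}})^{F\text{-ss}}$ are generic, and $H^1_f(F,\operatorname{ad}\rho)=0$.*

### Previous results

*Potential automorphy.* The polarizable case is due to [BLGGT] and [PT]. Beyond it, potential automorphy was known for symmetric powers of rank two systems [ACC, BCGNT] and for ordinary representations [Qi]. Matsumoto [Ma] treated potentially diagonalizable representations that satisfy a local conjugate self-duality condition at $p$ and are either essentially self-dual or have widely spaced weights.

*Irreducibility.* For polarizable $\pi$ it was known for a positive density of primes [PT], and for density one under restrictions on the rank, weight or monodromy group (see [BLGGT, FW, D]). So Theorem A(1) is new even for polarizable $\pi$. General results for non-polarizable $\pi$ were confined to small rank, such as $n=3,4$ over totally real fields [BH, Sh].

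*Local-global compatibility.* It is known for polarizable $\pi$, and in general up to semisimplification [Va, He, AHTW1]. For non-polarizable $\pi$, the monodromy was known in rank two cases [AN, Ya, Ma]. Under irreducibility hypotheses, [Ma] also treats ordinary primes, and a positive density of primes when $\pi$ is essentially self-dual or has Hodge–Tate gaps at least $n$.

*Rigidity.* Without self-duality it was proved under hypotheses on the residual and local representations [A, Ma], and then under hypotheses on the $p$-adic representation alone [AHTW2]. Those theorems apply at some primes that Theorem A misses. We do not prove Theorem A for all $p$.

### Method

In [BLGGT] the weight is changed using global lifts of $\bar\rho$ with prescribed local behaviour. Without self-duality such lifts need not exist, so we change weight on the patched space instead.

A sum of crystalline characters is a $p$-adic limit of ordinary representations. It therefore gives a point, usually of non-dominant weight, on a patched eigenvariety. The geometry of the trianguline variety then produces a classical point nearby.

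The obstacle is that patched cohomology is not known to lie in a single degree. We restrict scalars to a smaller power series ring, over which Euler characteristics can be nonzero, and work only with these.

The argument borrows from several sources: the patching of complexes in [CG, KT, GN], the Euler characteristic form of Taylor's Ihara avoidance in [ACC], Urban's use of traces [Ur], and the classicality argument of Breuil–Hellmann–Schraen [BHS2].

Sections 2–7 prove Theorem D. We assume $n\geq2$, since $n=1$ is class field theory.

## 2. Reductions and local facts

### 2.1. Genericity

A Frobenius-semisimple $(r,N)$ is generic exactly when $N$ lies in the open $\operatorname{Aut}(r)$-orbit in the space of monodromy operators for $r$. Local components of cuspidal representations have generic parameters [Al, Lemma 1.1.3]. So, given compatibility up to semisimplification, full compatibility at $v$ is equivalent to genericity of $\mathrm{WD}^{F\text{-ss}}$.

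Genericity and the vanishing of $H^1_f$ both descend along finite extensions.

### 2.2. Base change

Soluble base change and descent [ACC, Proposition 6.5.13] let us replace $F$ by a soluble CM extension. We choose it as in [ACC, §6.5.12], with enough auxiliary primes split to preserve (ii) and (iii). We may then assume the following.

* $F$ is imaginary. For each $\bar v\mid p$ of $F^+$ there is another $\bar v'\mid p$ such that the remaining $p$-adic places have total degree greater than $[F^+:\mathbb Q]/2$.
* $S=S_p\sqcup S_u\sqcup S_a$ is a finite set of places, each part stable under conjugation. Here $S_p$ is the set of $p$-adic places, and $S_a$ is the set of places above two odd primes as in (iii). Both $\rho$ and $\pi$ are unramified outside $S_p\cup S_u$.
* Each prime that lies below $S$ or ramifies in $F$ splits in an imaginary quadratic subfield of $F$.
* For $v\in S_p\cup S_u$, $\bar\rho|_{G_{F_v}}$ is trivial and $\pi_v$ has Iwahori-fixed vectors.
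* For $v\in S_u$, $q_v\equiv1\bmod p$ and $\rho$ is unipotently ramified.
* For $v\in S_p$, $\rho|_{G_{F_v}}$ is crystalline and lies on the same component of the crystalline lifting space as a sum of characters.

Fix a large coefficient field $E$, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. Points of rigid spaces are $\overline{\mathbb Q}_p$-points, with the $p$-adic topology. We normalize $\operatorname{val}(p)=1$. Uniformizers $\varpi_v$ correspond to geometric Frobenius, and the cyclotomic character $\epsilon$ has weight $-1$.

### 2.3. Notation at $p$

Let $G=\prod_{v\mid p}\mathrm{GL}_n(F_v)$. Let $K_p\supset I$ be its standard maximal compact and Iwahori subgroups, and $B\supset T$ the upper triangular and diagonal subgroups. Put
$$T_0=T\cap K_p,\qquad T^+=\{t:\operatorname{val}t_{v,1}\ge\dots\ge\operatorname{val}t_{v,n}\},\qquad t_0=\operatorname{diag}(p^{n-1},\dots,p,1).$$
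Let $\widehat T$ be the rigid space of continuous characters of $T$. The *slope* of $\delta\in\widehat T$ is $\operatorname{val}\delta(t_0)$. Call $\delta$ *integral* if $\operatorname{val}\delta\ge0$ on $T^+$. Every element of $T^+$ divides a power of $t_0$, so an integral character of slope $0$ is unit-valued.

Let $\Sigma=\operatorname{Hom}(F,\overline{\mathbb Q}_p)$ and $W=S_n^\Sigma$. For $a\in(\mathbb Z^n)^\Sigma$ put $z^a(t)=\prod_{\tau,i}\tau(t_i)^{a_{\tau,i}}$. For a tuple $\varphi=(\varphi_{v,i})$ of nonzero scalars, let $\mathrm{unr}(\varphi)$ be the unramified character sending $\varpi_v$ in position $i$ to $\varphi_{v,i}$. Put
$$\mu_a=z^{a-(0,1,\dots,n-1)},\qquad\theta_\varphi=\mathrm{unr}\big((q_v^{1-i}\varphi_{v,i})\big),\qquad\eta=(1,\epsilon^{-1},\dots,\epsilon^{1-n}),$$
$$\delta_{a,\varphi}=z^{-a}\,\mathrm{unr}(\varphi)=\theta_\varphi\,\mu_a^{-1}\,\eta .$$

A *Hodge type* is an $h\in(\mathbb Z^n)^\Sigma$ with $\operatorname{gap}(h):=\min(h_{\tau,i+1}-h_{\tau,i})\geq1$. For $1\neq w\in W$,
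$$\operatorname{slope}(\delta_{wh,\varphi})\le\operatorname{slope}(\delta_{h,\varphi})-\operatorname{gap}(h).\tag{2.1}$$
Let $V_h$ be the algebraic induction of $\mu_h$ from $B$, over $\mathcal O$. It has lowest weight $\mu_h$. Cuspidal cohomology with coefficients in $V_h$ has Hodge–Tate weights $h$.

Call $\varphi$ *unlinked* if $\varphi_{v,i}/\varphi_{v,j}\notin\{1,q_v\}$ for $i\ne j$. Let $\mathcal H_p$ be the Iwahori–Hecke algebra of $G$.

**(L1)** If $\varphi$ is unlinked, then $\mathcal H_p$ has a unique simple module with the corresponding central character, namely the principal series. Its $K_p$-invariants form a line. The character $\theta_\varphi$ of the operators $[ItI]$, $t\in T^+$, occurs in it exactly once.

Let $h_0$ be the Hodge type of $\pi$. Order the Frobenius eigenvalues of each $r_\iota(\pi)|_{G_{F_v}}$, $v\mid p$, by increasing valuation, and call the result $\varphi_0$. Ordinarity shows that $\delta_{h_0,\varphi_0}$ is unit-valued.

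By [He, Theorem 1.1], $\varphi_0$ gives the cuspidal support of $\pi_p$. Each $\pi_v$ is generic, hence induced from twisted Steinberg representations. Its Jacquet module therefore contains every shuffle of its segments $(\alpha,q_v\alpha,\dots)$. In particular, **$\theta_{\varphi_0}$ occurs in $\iota^{-1}\pi_p^I$**.

### 2.4. Lifting spaces at $p$

Let $R_v^\square$ be the unrestricted lifting ring of $\bar\rho|_{G_{F_v}}$, and $\mathfrak X_p$ the generic fibre of $\widehat\otimes_{v\mid p}R_v^\square$. Let $R^h$ be the $\mathcal O$-flat crystalline quotient of Hodge type $h$. Its generic fibre $\mathfrak X^h$ is smooth of pure dimension $n^2|S_p|+[F:\mathbb Q]n(n-1)/2$, or empty [Ki].

A *refinement* of $r\in\mathfrak X^h$ is an ordering $\varphi$ of its crystalline Frobenius eigenvalues. An unlinked refinement defines flags in $D_{\rm cris}(r)$. Let $w(r,\varphi)\in W$ be their position relative to the Hodge filtration, normalized so that $r$ is trianguline with parameter $\delta_{w(r,\varphi)h,\varphi}$. General position is $w=1$.

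Let $X_{\rm tri}\subset\mathfrak X_p\times\widehat T$ be the product of the trianguline varieties at the places above $p$.

**(L2)** [BHS1, Théorème 2.6; BHS2, Corollary 3.7.10 and Theorem 4.2.3]. The space $X_{\rm tri}$ is Zariski closed, of pure dimension $n^2|S_p|+[F:\mathbb Q]n(n+1)/2$. Let $\varphi$ be an unlinked refinement of $r\in\mathfrak X^h$. Then $(r,\delta_{wh,\varphi})\in X_{\rm tri}$ if and only if $w\le w(r,\varphi)$ in the Bruhat order, and $X_{\rm tri}$ is normal at these points. (The labelling in [BHS2] differs from ours by the longest element.)

**Lemma 2.1.**

1. *If $\varphi$ is an unlinked refinement of $r\in\mathfrak X^h$ and $w\le w(r,\varphi)$, then $(r,\varphi)$ is a limit of such pairs $(r',\varphi')$ with $w(r',\varphi')=w$.*
2. *Let $\delta_{h,\varphi}$ be integral of slope at most $c$, with $\operatorname{gap}(h)$ large in terms of $c$. Then $\varphi$ is unlinked, and $w(r,\varphi)=1$ whenever $\varphi$ refines $r\in\mathfrak X^h$. If $c=0$, then $\operatorname{gap}(h)\ge2$ suffices, and such an $r$ is ordinary.*
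3. *The ordinary points of $\mathfrak X^h$, if any, lie on one geometrically irreducible component $\mathfrak O^h$.*

*Proof.* (1) This is as in the proof of [BHS2, Theorem 4.2.3]. On the torsor of Frobenius eigenbases over a neighbourhood of $r$, the Hodge filtration defines a map to a product of flag varieties. This map is smooth, because an Artinian deformation of a weakly admissible module is weakly admissible. It is therefore open. Flags of position $w$ are dense among those of position at least $w$.

(2) Write $\delta=\delta_{h,\varphi}$, and let $e_v$ be the ramification index of $F_v$. Then
$$\operatorname{val}\varphi_{v,i}=\operatorname{val}\delta_{v,i}(\varpi_v)+e_v^{-1}\sum_{\tau\mid v}h_{\tau,i}.$$
The first term is bounded in terms of $c$, and is zero if $c=0$. So consecutive valuations differ by more than $\operatorname{val}q_v$, and $\varphi$ is unlinked.

For $w=w(r,\varphi)$, weak admissibility gives $\sum_{i\le j}\operatorname{val}\varphi_{v,i}\ge e_v^{-1}\sum_{\tau\mid v}\sum_{i\le j}(wh)_{\tau,i}$ for all $j$. This forces $w=1$. If $c=0$ these are equalities, so the flag comes from subrepresentations.

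(3) Conjugate an ordinary point into upper triangular form by $\mathrm{GL}_n(\overline{\mathbb Z}_p)$. Contract it to its diagonal by a cocharacter, and then vary the unramified parts of the characters. Since $\bar\rho|_{G_{F_v}}$ is trivial, each step moves in a connected family inside the smooth space $\mathfrak X^h$. ∎

### 2.5. Lifting rings away from $p$

For $v\in S_a$, condition (iii) gives $H^2(F_v,\operatorname{ad}\bar\rho)=0$. So $R_v^\square$ is formally smooth of relative dimension $n^2$.

Let $\Gamma_u$ be the maximal $p$-power quotient of $\prod_{v\in S_u}(k_v^\times)^n$. Fix a character $\chi_0$ of $\Gamma_u$ whose $n$ components at each $v$ are distinct. Below, $\chi$ denotes $1$ or $\chi_0$. For $v\in S_u$, let $R_v^\chi$ classify lifts whose characteristic polynomials on inertia are prescribed by $\chi$, with the sign convention of [ACC, §6.5].

**(L3)** [Ta, Proposition 3.1; ACC, Propositions 6.2.16–17]. The rings $R_v^1$ and $R_v^{\chi_0}$ agree modulo $\varpi$. Both have pure dimension $n^2+1$, with generic points of characteristic zero. The spectrum of $R_v^{\chi_0}$ is irreducible. Each generic point of $\operatorname{Spec}R_v^1/\varpi$ lies on a unique component of $\operatorname{Spec}R_v^1$.

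We take $E$ large enough that all these components are geometrically irreducible. Components of completed tensor products are then products of components [BLGHT, Lemma 3.3].

## 3. Patching

### 3.1. Global inputs

Let $K=K_pK^p$, where $K_v$ is Iwahori for $v\in S_u$, pro-$v$ Iwahori for $v\in S_a$, and maximal elsewhere. It is neat [ACC, Lemma 6.5.2]. Modules for its quotient $\Gamma=K_p\times\Gamma_u$ define local systems on the locally symmetric space $X_K$.

Let $\mathfrak m$ be the Hecke maximal ideal of $\bar\rho$, and $R_\emptyset$ the universal deformation ring of $\bar\rho$ on $G_{F,S}$. Let $\mathcal T$ be a power series ring over $\mathcal O$ in $n^2|S|-1$ framing variables. Put $l_0=n[F^+:\mathbb Q]-1$ and $q_0=[F^+:\mathbb Q]n(n-1)/2$.

By (ii), the group $\bar\rho(G_{F(\zeta_p)})$ is adequate [Th, Appendix]. By (iii), $\zeta_p\notin F$. We use three known results.

**(P1) Taylor–Wiles systems** ([MT], Theorem 2.14 and the proofs of Theorems 1.2–1.3, following [ACC, §§6.2, 6.5]). There is an integer $q$, and for each $N\geq1$ there are the following data:

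* a set $Q_N$ of places outside $S$;
* levels $K_1(Q_N)\lhd K_0(Q_N)\subset K$, differing from $K$ only at $Q_N$, whose quotient $\Delta_N$ is a product of $q$ cyclic $p$-groups of order at least $p^N$;
* a Hecke maximal ideal $\mathfrak n_N$ above $\mathfrak m$, involving operators at $Q_N$;
* a deformation ring $R_{Q_N}$, unrestricted at $S$, which is an $\mathcal O[\Delta_N]$-algebra with coinvariants $R_\emptyset$.

The framed ring $R_N=R_{Q_N}\widehat\otimes\mathcal T$ is a quotient of
$$R_\infty=\big(\widehat\otimes_{v\in S}R_v^\square\big)[[x_1,\dots,x_g]],\qquad g=q-n^2[F^+:\mathbb Q],$$
as an algebra over $\widehat\otimes_{v\in S}R_v^\square$. For finite continuous $\mathcal O[\Gamma]$-modules $V$ there are natural isomorphisms $R\Gamma(X_{K_0(Q_N)},V)_{\mathfrak n_N}\cong R\Gamma(X_K,V)_{\mathfrak m}$, Hecke equivariant away from $Q_N$.

**(P2) Local-global compatibility for torsion classes.** Let $\mathbb T_N(h,\chi)$ be the Hecke algebra of $H^*(X_{K_1(Q_N)},V_h\otimes\chi)_{\mathfrak n_N}$. We include the integral spherical operators at $p$ and, when $\chi=1$, the centres of the Iwahori–Hecke algebras $\mathcal H_v$ for $v\in S_u$.

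There is an ideal $J$, nilpotent of exponent independent of $N$, and an $\mathcal O[\Delta_N]$-algebra map $R_{Q_N}\to\mathbb T_N(h,\chi)/J$. It matches Frobenius and Hecke polynomials at the good places. Its local lifts factor through $R^h$ and through $R_v^\chi$ for $v\in S_u$. In addition:

* (a) For $v\mid p$, the crystalline Frobenius polynomial equals the Hecke polynomial, after both are multiplied by a power of $p$ depending only on $h$.
* (b) For $v\in S_u$ and $\chi=1$, the characteristic polynomial of a Frobenius lift equals the Hecke polynomial with coefficients in the centre of $\mathcal H_v$.

This combines [ACC, Theorems 2.3.7 and 3.1.1], the compatibility at $Q_N$ from [MT], and [He, Theorem 1.4] for the trivial type, which refines [CN]. One takes the sum of their nilpotent ideals. The twist by $\chi$ is handled by Hochschild–Serre for the $\Gamma_u$-cover.

**(P3) Rational cohomology** [ACC, Theorem 2.4.10]. At any level $K'$, the group $H^*(X_{K'},V_h)_{\mathfrak m}\otimes\overline{\mathbb Q}_p$ lies in degrees $[q_0,q_0+l_0]$. It is a sum of copies of $(\iota^{-1}\Pi^\infty)^{K'}$, where $\Pi$ runs over all RAC representations with Hodge type $h$ and residual representation $\bar\rho$.

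Put $S_\infty=\mathcal T[[\mathbb Z_p^q]]$, with augmentation ideal $\mathfrak a$. Fix surjections $S_\infty\to S_N:=\mathcal T[\Delta_N]$. Let $R_\infty^{h,\chi}$ be the quotient of $R_\infty$ defined by $R^h$ and the $R_v^\chi$. Write its reduced generic fibre as $\mathfrak X^h\times\mathfrak Y^\chi$, and put $\mathfrak Y=\mathfrak Y^1$. If nonzero, $R_\infty^{h,\chi}$ has pure dimension $d+1$, where
$$d=n^2|S|+q-n[F^+:\mathbb Q]=\dim S_\infty-1-l_0.$$

### 3.2. The patched complex

For a complex $C$ of right $\mathcal O[[\Gamma]]$-modules, write $C(V)=C\otimes_{\mathcal O[[\Gamma]]}V$ and $C^I(V)=C\otimes_{\mathcal O[[I\times\Gamma_u]]}V$. All actions on complexes are up to homotopy.

**Proposition 3.1.** *There are a power series ring $P$ over $S_\infty$, surjections $P\to R_\infty\to R_\emptyset$, and a bounded complex $C$ of finite projective $S_\infty[[\Gamma]]$-modules with an action of the $S_\infty$-algebra $P$, with the following properties.*

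1. *For $t\in T^+$ there is a chain map $[t]:C\to C\otimes_{\mathcal O[[I]]}\mathcal O[[ItI]]$, linear over $S_\infty[[I\times\Gamma_u]]$. Up to homotopy, these maps are multiplicative in $t$, trivial on $T_0$, and commute with $P$.*
2. *$\mathcal H_p$ acts on $C^I(V_h\otimes\chi)[1/p]$, with $[ItI]$ acting as $[t]$. The idempotent of $K_p$ cuts out $C(V_h\otimes\chi)[1/p]$. For $v\in S_u$, $\mathcal H_v$ acts on $C(V_h)$. These actions commute with $P$.*
3. *On $C(V_h\otimes\chi)$, the kernel of $P\to R_\infty^{h,\chi}$ acts nilpotently, and the identities (a), (b) of (P2) hold modulo nilpotents.*
4. *The ideal $\mathfrak a$ maps to zero in $R_\emptyset$, and the maps $R_v^\square\to R_\emptyset$ come from a representative of the universal deformation. Compatibly with (2),*
$$C(V_h)/\mathfrak a\simeq R\Gamma(X_K,V_h)_{\mathfrak m},\qquad C^I(V_h)/\mathfrak a\simeq R\Gamma(X_{IK^p},V_h)_{\mathfrak m}.$$
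*On the $\Pi$-part of the cohomology of the first complex, $P$ acts through the point $r_\iota(\Pi)$ of $R_\emptyset$.*

*Proof.* **Finite level.** Consider the $(\Delta_N\times\Gamma)$-cover of $X_{K_0(Q_N)}$, with the covering group taken discrete. Its singular chains carry commuting actions of $G$ and of the Hecke operators away from $p$. By Borel–Serre, they are homotopy equivalent to a bounded complex of finite free $\mathbb Z[\Delta_N\times\Gamma]$-modules.

On the dual of this finite complex, $[ItI]$ is given by matrices with entries supported on $ItI$. The relations among Hecke operators hold up to homotopies of the same form (compare [Ur, §4.2]).

Extend scalars to $S_N[[\Gamma]]$. The ring of endomorphisms up to homotopy is now profinite, so $\mathfrak n_N$ determines an idempotent. Let $C_N$ be a minimal complex representing its image. The multiplicities of the indecomposable projectives in $C_N^i$ are the numbers $\dim H^i(X_K,\sigma)_{\mathfrak m}$, for simple $k[[\Gamma]]$-modules $\sigma$, by (P1). They do not depend on $N$.

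Let $\mathbb T_N$ be the closed $S_N$-algebra of endomorphisms of $C_N$ generated by the good spherical operators. It is local. Both $\mathbb T_N$ and $R_N$ map to $\prod_{h,\chi}(\mathbb T_N(h,\chi)/J)\widehat\otimes\mathcal T$. By Carayol's theorem, $R_N$ is topologically generated over $\mathcal T$ by traces of Frobenius. So its image lies in the image of $\mathbb T_N$.

Fix a surjection $P_0\to R_\infty$ from a power series ring over $\mathcal O$. Lift the resulting map from $P_0$ to that image to a map $P_0\to\mathbb T_N$. Then $P=P_0\widehat\otimes S_\infty$ acts on $C_N$ and surjects onto $R_N$. Lift this surjection to a map $\phi_N:P\to R_\infty$ extending the fixed map on $P_0$. We choose representatives of the universal deformations over $R_{Q_N}$ that lift a fixed one over $R_\emptyset$.

**The limit.** Lift all the matrices of differentials, operators and homotopies from $S_N$ to $S_\infty$. They have fixed sizes and entries in compact sets, so they converge along a fixed nonprincipal ultrafilter. The kernels of $S_\infty\to S_N$ tend to zero, so all relations hold in the limit. This gives $C$, the action of $P$, and (1).

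The same procedure applies to $C_N^I(V_h\otimes\chi)$ and $C_N(V_h\otimes\chi)$, with integral forms of the Hecke algebras, and to the homotopy equivalences from (P1). Let $\phi=\lim\phi_N$, and let $R_\infty\to R_\emptyset$ be the limit of the maps $R_\infty\to R_N\to R_\emptyset$. Surjectivity is seen on cotangent spaces. Statements (2) and (4) hold at each level $N$, hence in the limit.

For (3), suppose $\phi(f)$ vanishes in $R_\infty^{h,\chi}$. Correcting $f$ by small elements of $P_0$, write $f=\lim f_N$ with $\phi_N(f_N)$ vanishing there. By (P2), a fixed power of $f_N$ kills $H^*C_N(V_h\otimes\chi)$. So a fixed power $f_N^b$ is null-homotopic [KT, Lemma 2.5].

Modulo $\mathfrak m_{S_\infty}^i$, the ring $P$ acts through finite local rings of size bounded independently of $N$. Hence $f$ and $f_N$ act alike there, for all $N$ in a set of the ultrafilter. Thus $f^b$ is null-homotopic on $C(V_h\otimes\chi)/\mathfrak m_{S_\infty}^i$ for every $i$, and so on $C(V_h\otimes\chi)$. The identities (a) and (b) are treated in the same way. ∎

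The next lemma removes the defect $l_0$.

**Lemma 3.2.** *There is a subring $\Lambda=\mathcal O[[s_1,\dots,s_d]]\subset S_\infty$ such that $C$ is homotopy equivalent, over $\Lambda[[\Gamma]]$, to a bounded complex $C'$ of finite projective $\Lambda[[\Gamma]]$-modules.*

*Proof.* By Proposition 3.1(3), $H^*C(V_h/\varpi)$ has dimension at most $d$ over $P$. It is finite over $S_\infty$, so the same bound holds over $S_\infty$.

The module $V_h/\varpi$ contains the simple algebraic module of the same highest weight once, and its other constituents have smaller highest weight. By induction and long exact sequences, $\dim H^*C(\sigma)\le d$ for every simple algebraic module $\sigma$. Each of the finitely many simple $k[[\Gamma]]$-modules is the restriction of such a module.

By prime avoidance, choose a regular sequence $\varpi,s_1,\dots,s_d$ in $S_\infty$ such that $H^*C(\sigma)$ is finite over $\Lambda$ for all simple $k[[\Gamma]]$-modules $\sigma$. Then $S_\infty$ is topologically free over $\Lambda$, so $C$ consists of projective profinite $\Lambda[[\Gamma]]$-modules. Each $C(\sigma)\otimes_\Lambda k$ has finite cohomology. Hence the minimal complex of $C$ over $\Lambda[[\Gamma]]$ has finitely generated terms. ∎

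We transport all operators to $C'$.

**Lemma 3.3.** *After localization at $\mathfrak a$, the complexes $C(V_h)$ and $C^I(V_h)$ have cohomology only in degree $q_0+l_0$. It is zero or Cohen–Macaulay of dimension $d$.*

*Proof.* The ring $(S_\infty)_{\mathfrak a}$ is regular of dimension $d+l_0$. The localized cohomology has dimension at most $d$ by Lemma 3.2. The fibre at $\mathfrak a$ lies in degrees $[q_0,q_0+l_0]$ by (P3). Apply the Calegari–Geraghty lemma [KT, Lemma 2.9] and the Auslander–Buchsbaum formula. ∎

## 4. A multiplicity function

### 4.1. Conservation of number

**Lemma 4.1.** *Let $A$ be a normal noetherian domain over $E$. Let a commutative $A$-algebra $\mathcal B$ act on a bounded complex $\mathcal L$ of finite projective $A$-modules. Let $Z_j=V(\mathfrak p_j)$ be the components of $\operatorname{Supp}_{\mathcal B}H^*\mathcal L$ that dominate $\operatorname{Spec}A$, and put $m_j=\sum_i(-1)^i\operatorname{length}(H^i\mathcal L)_{\mathfrak p_j}$.*

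*For $y:\mathcal B\to\overline{\mathbb Q}_p$, let $m(y)$ be the Euler characteristic of the generalized $y$-eigenspace of $H^*(\mathcal L\otimes_{A,y}\overline{\mathbb Q}_p)$. Then*
$$m(y)=\sum_{Z_j\ni y}m_j\,e_j(y),\qquad\text{with integers }e_j(y)\ge1.$$

*Proof.* We may replace $\mathcal B$ by its image, which is finite over $A$. Let $\widetilde A$ be the integral closure of $A$ in a large finite Galois extension of its fraction field. The alternating trace of $b\in\mathcal B$ lies in $A$. Computed at the generic point, it is $\sum_jm_j\sum_\sigma\sigma(b)$, where $\sigma$ runs over the $A$-embeddings $\mathcal B/\mathfrak p_j\to\widetilde A$.

Extend $y|_A$ to $\omega:\widetilde A\to\overline{\mathbb Q}_p$ and specialize. Linear independence of characters gives the formula, with $e_j(y)=\#\{\sigma:\omega\sigma=y\}$. This is positive for $y\in Z_j$, because the Galois group permutes the extensions of $y|_A$ transitively. ∎

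### 4.2. Classical multiplicities

Let $\mathfrak P$ be the generic fibre of $\operatorname{Spf}P$, and let $x\in\mathfrak P$. Define two integers.

* $m_h(x)$ is the Euler characteristic of the generalized $x$-eigenspace of $H^*(C'(V_h)\otimes_{\Lambda,x}\overline{\mathbb Q}_p)$.
* $m_h^I(x,\varphi)$ is the Euler characteristic of the generalized $(x,\theta_\varphi)$-eigenspace of $H^*(C'^I(V_h)\otimes_{\Lambda,x}\overline{\mathbb Q}_p)$.

**Lemma 4.2.** *Let $\varphi$ be unlinked. The second eigenspace vanishes unless $x\in\mathfrak X^h\times\mathfrak Y$ and $\varphi$ refines its $\mathfrak X^h$-component. In that case $m_h^I(x,\varphi)=m_h(x)$. The same holds with $V_h\otimes\chi$ and $\mathfrak Y^\chi$.*

*Proof.* In each degree, the generalized $x$-eigenspace at level $I$ is a finite-dimensional $\mathcal H_p$-module. By (L1), the multiplicity of $\theta_\varphi$ in it equals the multiplicity of the central character of $\varphi$ in its $K_p$-invariants. Now apply Proposition 3.1(2) and (3). ∎

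### 4.3. Finite slope multiplicities

Let $A$ be a reduced affinoid algebra and $\nu:T\to A^\times$ a continuous character. Let $\overline N$ be the group of lower unipotent matrices in $I$. Matrix entries identify it with a free $\mathbb Z_p$-module.

For $u\gg0$, let $\mathcal A_\nu$ be the Banach module of functions $f:BI\to A$ that satisfy $f(bg)=\nu(b)f(g)$ and are analytic on each additive coset of $p^u\overline N$. The monoid $IT^+I$ acts by right translation, and
$$(tf)(\bar n)=\nu(t)\,f(t^{-1}\bar nt).$$
So $t_0$ acts compactly. If $\nu$ is unit-valued, all these operators have norm at most $1$.

Given $(x,\delta)\in\mathfrak P\times\widehat T$, write $\delta=\theta\nu^{-1}\eta$ with $\theta$ unramified. Let $\Lambda$ act on $\mathcal A_\nu$ through $x$, and let $\Gamma_u$ act trivially. Define $m(x,\delta)$ to be the Euler characteristic of the generalized $(x,\theta)$-eigenspace of $P[T^+]$ in
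$$H^*\big(C'\otimes_{\Lambda[[I\times\Gamma_u]]}\mathcal A_\nu\big).$$
This eigenspace is finite-dimensional, by compactness. It does not depend on the factorization of $\delta$. Taking $\nu$ unit-valued shows that **$m(x,\delta)\ne0$ only if $\delta$ is integral**.

**Proposition 4.3.** *The number $m(x,\delta)$ is independent of $u$. For all $x$, $h$ and $\varphi$,*
$$m_h^I(x,\varphi)=\sum_{w\in W}\operatorname{sgn}(w)\,m(x,\delta_{wh,\varphi}).\tag{4.1}$$
*In particular, $m^I_h(x,\varphi)=m(x,\delta_{h,\varphi})$ if $\operatorname{slope}(\delta_{h,\varphi})<\operatorname{gap}(h)$.*

*Proof.* Fix $x|_\Lambda$ and $\nu$. Let $f\in P$ and $t\in t_0T^+$. Riesz theory shows that the alternating trace of the compact chain map $f[t]$ is
$$\sum_{(x,\theta)}m(x,\theta\nu^{-1}\eta)\,f(x)\,\theta(t).$$
These traces determine the multiplicities. Indeed, for $b\in P[T^+]$, the generating series of the traces of $b[t_0]^j$, $j\geq1$, is the meromorphic function $\sum m\,b(x,\theta)\,\theta(t_0)/(1-\theta(t_0)Y)$. Its residues are finite sums, to which linear independence of characters applies.

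Next, every $g\in ItI$ is $I$-conjugate to an element of $tT_0$. To see this, note that right translation by $g$ is a contraction of $B\backslash BI=\overline N$. Conjugating by its fixed point puts $g$ in the form $n_0t'$, with $t'\in tT_0$ and $n_0\in I$ upper unipotent. Since $t'$ contracts the upper unipotent subgroup, a further conjugation removes $n_0$.

The only coset of $p^u\overline N$ that $t'$ maps into itself is the one containing the identity. Computing on monomials there gives
$$\operatorname{tr}(g\mid\mathcal A_\nu)=\nu(t')\prod_\tau\prod_{i<j}\big(1-\tau(t'_i/t'_j)\big)^{-1}.$$
This does not depend on $u$. By Weyl's character formula,
$$\operatorname{tr}(g\mid V_h[1/p])=\sum_w\operatorname{sgn}(w)\operatorname{tr}(g\mid\mathcal A_{\mu_{wh}}).$$
By linearity and continuity, the identity extends to matrices over $\Lambda[[ItI]]$, and so to $f[t]$. This proves (4.1). The last assertion follows from (2.1), since the terms with $w\ne1$ have negative slope. ∎

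Put $X=X_{\rm tri}\times\mathfrak Y$. It is a closed subspace of $\mathfrak P\times\widehat T$, of pure dimension $d+n[F:\mathbb Q]$. Call a point $(x,\delta)$ *algebraic* if $\delta=\delta_{a,\varphi}$ for some $a$ and $\varphi$. We do not require $a$ to be increasing.

**Proposition 4.4.** *Let $y\in\mathfrak P\times\widehat T$ be algebraic, of slope at most $c$, where $c\ge0$.*

1. *If $m(y)\ne0$, then $y\in X$. Moreover there are points $(x,\delta_{h,\varphi})$ of slope at most $c$, with $m\neq0$ and $\operatorname{gap}(h)$ arbitrarily large.*
2. *If $y$ is a normal point of $X$, then on some neighbourhood of $y$ in $X$, the function $m$ is either identically zero or nowhere zero.*

*Proof.* Map $\mathfrak P\times\widehat T$ to the product of $(\operatorname{Spf}\Lambda)^{\rm rig}$ and the character space of $T_0$. After extending scalars, choose a small polydisc $\Omega=\operatorname{Sp}A$ around the image of $y$. It has dimension $d+n[F:\mathbb Q]$. Let $\nu$ be the universal character $\delta^{-1}\eta$ of $T_0$, extended to $T$ trivially on uniformizers.

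After shrinking $\Omega$, the complex $C'\otimes\mathcal A_\nu$ has a decomposition $\mathcal L\oplus\mathcal L'$ into parts of slope at most $c$ and greater than $c$ for $[t_0]$ [Ur, §2.3]. The terms of $\mathcal L$ are finite projective over $A$, and the decomposition commutes with specialization. Some polynomial in $[t_0]$ is zero on $\mathcal L$ and invertible on $\mathcal L'$. So the off-diagonal blocks of any element of $P[T^+]$ are null-homotopic, and $A\otimes P[T^+]$ acts on $\mathcal L$.

Let $U\subset\mathfrak P\times\widehat T$ be the open locus of points above $\Omega$ of slope at most $c$. Lemma 4.1 gives
$$m=\sum_jm_je_j\quad\text{on }U,\tag{4.2}$$
where $e_j$ is positive on $Z_j$ and zero elsewhere. We discard the terms with $m_j=0$.

Each $Z_j$ is an irreducible affinoid, finite and surjective over $\Omega$. The map $P\to\mathcal O(Z_j)$ is automatically continuous, by Weierstrass preparation and the maximum principle. Since $A$, $P$ and $T^+$ generate $\mathcal O(Z_j)$, the space $Z_j$ is closed in $U$.

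The polydisc $\Omega$ is centred at an algebraic weight. So its points whose weight comes from a Hodge type $h$, with gap above any given bound, are Zariski dense. Hence the points $(x,\delta_{h,\varphi})\in Z_j$ that have large gap and lie on no other $Z_{j'}$ are Zariski dense in $Z_j$.

At such a point $m\neq0$ by (4.2). So $m_h^I(x,\varphi)\ne0$ by Proposition 4.3. By Lemmas 2.1(2) and 4.2, $x$ lies in $\mathfrak X^h\times\mathfrak Y$ and $\varphi$ is an unlinked refinement. By (L2), the point lies in $X$.

Thus $Z_j\subset X$, which proves (1). By dimension, each $Z_j$ is an irreducible component of $X\cap U$. Only one component passes through a normal point, so (4.2) gives (2). ∎

## 5. The ordinary components

Call a Hodge type $h$ *admissible* if $\operatorname{gap}(h)\ge2$ and $z^h|_{T_0}$ is residually trivial. Then $\mathfrak X^h$ has ordinary points.

**Proposition 5.1.** *Let $h$ be admissible, let $r\in\mathfrak X^h$ be ordinary, and let $\varphi$ be its refinement by increasing valuation. Let $x^p$ be a smooth point of $\mathfrak Y$. Then $m((r,x^p),\delta_{h,\varphi})\neq0$.*

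*Proof.* Twist the action of $IT^+I$ on $V_h[1/p]$ by an unramified character, so that uniformizers act trivially on the lowest weight line. The twisted action preserves $V_h$. Let $C^{\rm ord}(h,\chi)$ be the summand of $C'^I(V_h\otimes\chi)$ on which $[t_0]$ is invertible. It is a perfect complex over $\Lambda$.

**Step 1. Its Euler characteristic over $\Lambda$ is independent of $\chi$ and of the admissible $h$.** We may compute modulo $\varpi$, where $\chi$ is trivial. Projection to the lowest weight line, $V_h/\varpi\to k$, is $IT^+I$-equivariant, and $It_0I$ kills its kernel. So it induces a quasi-isomorphism on ordinary parts. Its target does not depend on the admissible $h$.

**Step 2. Ihara avoidance.** By Lemmas 2.1 and 4.2, the $P$-module $H^*C^{\rm ord}(h,\chi)[1/p]$ is supported on $\mathfrak O^h\times\mathfrak Y^\chi$. For $\chi=\chi_0$ this space is irreducible. Let $a_h$ be the alternating length at its generic point. For $\chi=1$ and a component $D$ of $\mathfrak Y$, let $b_{h,D}$ be the alternating length along $\mathfrak O^h\times D$.

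Let $\mathfrak q\subset P$ be a generic point of the special fibre of the closure of $\mathfrak O^h\times D$. By (L3), it lies on the closure of no other $\mathfrak O^h\times D'$, and it lies on the closure of $\mathfrak O^h\times\mathfrak Y^{\chi_0}$.

For a $P$-module $M$ finite over $\Lambda$, a prime filtration gives
$$\operatorname{length}(M/\varpi)_{\mathfrak q}-\operatorname{length}M[\varpi]_{\mathfrak q}=\sum_{\mathfrak p}\operatorname{length}(M_{\mathfrak p})\cdot\operatorname{length}\big(P/(\mathfrak p,\varpi)\big)_{\mathfrak q}.$$
Here $\mathfrak p\subset\mathfrak q$ runs over the primes of dimension $d+1$ in the support of $M$. They all have characteristic zero.

Apply this to the two complexes $C^{\rm ord}(h,\chi)$, which agree $P$-equivariantly modulo $\varpi$. It shows that a positive multiple of $a_h$ equals a positive multiple of $b_{h,D}$.

Also $a_h\ne0$ exactly when the Euler characteristic in Step 1 is nonzero. So if one $b_{h,D}$ is nonzero, then all are, for all admissible $h$.

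**Step 3. Some $b_{h,D}$ is nonzero.** By §2.3 and Proposition 3.1(4), $\pi$ gives a point $(x_0,\theta_{\varphi_0})$ above $\mathfrak a$ in the support of $H^*C^I(V_{h_0})[1/p]$. By Lemma 3.3, every component of the support through this point has dimension $d$, and its multiplicity has sign $(-1)^{q_0+l_0}$.

Lemma 4.1, applied over $\Lambda[1/p]$, now gives $m^I_{h_0}(x_0,\varphi_0)\ne0$. The slope is zero, so $m(x_0,\delta_{h_0,\varphi_0})\ne0$.

Propositions 4.4(1) and 4.3 then give a point $(x_1,\delta_{h_1,\varphi_1})$ of slope zero and large gap with $m^I_{h_1}(x_1,\varphi_1)\ne0$. Its component at $p$ is an ordinary lift of the trivial representation, so $h_1$ is admissible.

An ordinary point has only one refinement with unit-valued parameter. So $m^I_{h_1}(x_1,\varphi_1)$ is the multiplicity of $x_1$ in $C^{\rm ord}(h_1,1)$. By Lemma 4.1, some $b_{h_1,D}$ is nonzero.

**Conclusion.** The point $(r,x^p)$ lies on exactly one $\mathfrak O^h\times D$. By Lemma 4.1 and Proposition 4.3, $m((r,x^p),\delta_{h,\varphi})$ is a positive multiple of $b_{h,D}$, which is nonzero. ∎

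## 6. The potentially diagonalizable components

From now on, $h$ is the Hodge type of $\rho$, and $\mathfrak C$ is the component of $\mathfrak X^h$ containing $(\rho|_{G_{F_v}})_{v\mid p}$.

**Theorem 6.1.** *The support of $H^*C(V_h)$ contains $\mathfrak C\times\mathfrak Y$.*

*Proof.* Fix a component $D$ of $\mathfrak Y$, and a point $x^p\in D$ at which $\mathfrak Y$ is smooth. We omit $x^p$ from the notation. By (L2), $X$ is normal at all its points of the form $(r,\delta_{wh,\varphi})$, where $\varphi$ is an unlinked refinement of $r\in\mathfrak C$.

**Step 1. A point of possibly non-dominant weight.** By §2.2, $\mathfrak C$ contains a point $r=(\bigoplus_i\delta_{v,i})_v$ with each $\delta_{v,i}$ a crystalline character. Thus $\delta=\delta_{a,\varphi}$ with $a\in Wh$. After small unramified twists, we may assume that $\varphi$ is unlinked.

For $j\gg0$, put
$$h^{(j)}_{\tau,i}=a_{\tau,i}+i\,p^j\prod_{v\mid p}(q_v-1).$$
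This is an admissible Hodge type. Let $\delta^{(j)}$ agree with $z^{-h^{(j)}}$ on $T_0$ and with $\delta$ on uniformizers. The corresponding sum of characters $r^{(j)}$ is crystalline and ordinary of type $h^{(j)}$. So $m(r^{(j)},\delta^{(j)})\ne0$ by Proposition 5.1.

These points lie in $X$ and converge to the normal point $(r,\delta)$. By Proposition 4.4(2), $m(r,\delta)\ne0$.

**Step 2. A classical point.** Consider all triples $(r,\varphi,w)$ such that $r\in\mathfrak C$, $\varphi$ is an unlinked refinement of $r$, and $m(r,\delta_{wh,\varphi})\ne0$. Step 1 shows that one exists. Choose one with $w$ of minimal length.

By Proposition 4.4(1) and (L2), $w\le w(r,\varphi)$. By Lemma 2.1(1), there are pairs $(r',\varphi')$ arbitrarily close to $(r,\varphi)$ with $w(r',\varphi')=w$. We may take $r'\in\mathfrak C$, since $\mathfrak C$ is open in $\mathfrak X^h$. The points $(r',\delta_{wh,\varphi'})$ lie in $X$. So Proposition 4.4(2) lets us choose one with $m(r',\delta_{wh,\varphi'})\ne0$.

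Suppose that also $m(r',\delta_{w'h,\varphi'})\ne0$. This point lies in $X$, so $w'\le w(r',\varphi')=w$. Minimality gives $w'=w$.

Thus exactly one term of (4.1) is nonzero. With Lemma 4.2,
$$m_h(r')=m_h^I(r',\varphi')=\pm\, m(r',\delta_{wh,\varphi'})\ne0 .$$

**Step 3.** By Lemma 4.1, a $d$-dimensional component of the support of $H^*C(V_h)[1/p]$ passes through $(r',x^p)$. It lies in $\mathfrak X^h\times\mathfrak Y$, whose only component through that point is $\mathfrak C\times D$. So it equals $\mathfrak C\times D$. ∎

## 7. Proof of Theorem D

Let $x\in\mathfrak P(E)$ be the point given by $P\to R_\emptyset$ and $\rho$. It lies in $\mathfrak C\times\mathfrak Y$ and above $\mathfrak a$.

### Automorphy

By Theorem 6.1, $x$ is in the support of $H^*C(V_h)$. Kill the generators of $\mathfrak a$ one at a time and apply Nakayama's lemma. This shows that $x$ is in the support of $H^*(X_K,V_h)_{\mathfrak m}$.

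By (P3) and Proposition 3.1(4), $\rho\cong r_\iota(\Pi)$ for a RAC representation $\Pi$ with $\Pi^K\ne0$.

### Genericity

At $v\in S_a$, genericity follows from (iii). At $v\notin S_a\cup S_u$, the representation $\Pi_v$ is unramified and generic, and $\rho$ is unramified or crystalline with the same Frobenius eigenvalues.

Fix $v\in S_u$. We detect the monodromy by parahoric fixed vectors, as in [Ma]. Write $\mathrm{WD}(\rho|_{G_{F_v}})=(\Phi,N)$, where $\Phi$ is the image of a Frobenius lift. Let $\lambda$ be the Jordan type of $N$. Let $e\in\mathcal H_v[1/p]$ be the idempotent of the parahoric subgroup whose block sizes form the transposed partition $\lambda^t$.

For $\gamma$ near $1$ in the centralizer of $N$, replacing $\Phi$ by $\Phi\gamma$ gives a point $x_\gamma\in\mathfrak C\times\mathfrak Y$. The eigenvalues of $\Phi\gamma$ form segments $\{\alpha_i,\dots,q_v^{\lambda_i-1}\alpha_i\}$. The centralizer is connected. For $\gamma$ in a dense open subset of it, no ratio of eigenvalues from different segments lies in $\{1,q_v^{\pm1}\}$.

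Every irreducible representation with such a cuspidal support is fully induced from Iwahori-spherical representations of $\prod_i\mathrm{GL}_{\lambda_i}(F_v)$ [Ze, §8]. Some conjugate of the Young subgroup $S_{\lambda^t}$ meets $S_\lambda$ trivially. So Mackey's formula shows that $e$ does not kill such a representation.

By Theorem 6.1, the fibre of $H^*C(V_h)$ at $x_\gamma$ is a nonzero $\mathcal H_v$-module. By Proposition 3.1(3), its constituents have the cuspidal support just described. So $x_\gamma$ lies in the support of $eH^*C(V_h)[1/p]$. This support is closed, so it contains $x$. Nakayama's lemma and strong multiplicity one give $e\Pi_v\ne0$.

Let $N'$ be the monodromy operator of the parameter of $\Pi_v$, with Jordan type $\lambda'$. Then $\Pi_v$ is induced from twisted Steinberg representations of sizes $\lambda_i'$. A Steinberg representation has no fixed vectors under a parahoric larger than the Iwahori. So $e\Pi_v\ne0$ yields a matrix of zeros and ones with row sums $\lambda'_i$ and column sums $\lambda^t_j$. Hence, for all $s$,
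$$\dim\ker N^s=\sum_{j\le s}\lambda^t_j\le\sum_i\min(s,\lambda'_i)=\dim\ker N'^s .$$

The two parameters have the same semisimplification, and $N'$ lies in the open orbit. So on each eigenspace of the semisimplified Frobenius, $N'^s$ has rank at least that of $N^s$. The inequality above forces all these ranks to be equal. They determine the orbit. Thus $(\Phi,N)^{F\text{-ss}}$ is the parameter of $\Pi_v$, and is generic.

### The Selmer group

We follow the idea of [A, §2]. Let $\widehat R$ be the completed local ring of $R_\infty^{h,1}[1/p]$ at $x$, with maximal ideal $\mathfrak n$. Infinitesimal deformations in characteristic zero of a unipotently ramified representation are unipotently ramified. So by genericity, [Al, Proposition 1.2.2] and [Ki], the ring $\widehat R$ is a power series ring over $E$.

Put $M=H^{q_0+l_0}C(V_h)\otimes_P\widehat R$. By Lemma 3.3 and Theorem 6.1, $M$ has full support. By (P3) and Proposition 3.1(4), $\mathfrak n$ kills $M/\mathfrak aM$. So $\mathfrak nM=\mathfrak aM$.

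Suppose $\mathfrak a\widehat R\neq\mathfrak n$. Then some surjection $\widehat R\to E[[t]]$ sends $\mathfrak a$ into $(t^2)$. The module $M'=M\otimes_{\widehat R}E[[t]]$ has positive rank and satisfies $tM'=t^2M'$, which is impossible.

Hence $\widehat R/\mathfrak a\widehat R=E$. This ring surjects onto the ring classifying deformations of $\rho$ that are unramified outside $S$ and crystalline at $p$. So the tangent space of the latter vanishes, and $H^1_f(F,\operatorname{ad}\rho)=0$.

By §§2.1–2.2, this proves Theorem D. ∎

## 8. Proofs of Theorems A, B and C

### Proof of Theorem C

Qian's theorem [Qi, Theorem 1.1] is stated for one representation. To treat several, we use the output of his Dwork family construction, taken just before he applies automorphy lifting.

**Qian's construction** [Qi, §4]. *Let $p$ be odd, $n\ge2$, and $\bar r:G_F\to\mathrm{GL}_n(\overline{\mathbb F}_p)$ continuous and semisimple. Let $H\supset F$ be a finite Galois extension of $\mathbb Q$, and $\mathcal E/\mathbb Q$ an elliptic curve without complex multiplication. Then there exist:*

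* *a prime $p'>2n+2$ of good ordinary reduction for $\mathcal E$, with $\operatorname{Gal}(H(\mathcal E[p'])/H)=\mathrm{GL}_2(\mathbb F_{p'})$;*
* *a CM field $L$, Galois over $\mathbb Q$ and linearly disjoint from $H(\mathcal E[p'])$;*
* *a $p$-adic member $V$ and a $p'$-adic member $V'$ of one compatible system over $FL$, both ordinary with regular weights,*

*such that $\overline V$ and $\overline{V'}$ are character twists of $\bar r$ and $\operatorname{Sym}^{n-1}\mathcal E[p']$ respectively.*

Let $\rho_1,\dots,\rho_s$ satisfy (i)–(iii), with dimensions $n_i\ge2$. Enlarge $H$ so that it is Galois over $\mathbb Q$ and contains $F$, $\zeta_p$ and the fields cut out by the $\bar\rho_i$.

Apply the construction to each $\bar\rho_i$ in turn, each time avoiding all the fields already introduced. Then $H$, the $\mathbb Q(\mathcal E[p_i'])$ and the $L_i$ are jointly linearly disjoint. Let $H_1$ be their compositum.

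By [ACC, Corollary 7.2.4], there are Galois number fields $H_2$ and $L_0$ with the following properties. The field $L_0$ is totally real. The fields $H_1,H_2,L_0$ are jointly linearly disjoint. Each $\operatorname{Sym}^{n_i-1}\mathcal E$ is automorphic over every totally real extension of $L_0$ that is linearly disjoint from $H_2$ over $\mathbb Q$.

Put $L=L_0L_1\cdots L_s$ and $F'=FL$. These symmetric powers are automorphic over $F'^+$, hence over $F'$, and they are ordinary at $p_i'$.

The Galois closure of $F'$ is linearly disjoint from $\mathbb Q(\mathcal E[p_i'])$. So $\overline{V_i'}$ is irreducible, and hence adequate, over $F'(\zeta_{p_i'})$. There is also a Galois element that is trivial on that closure and acts on $\mathcal E[p_i']$ by a scalar $\alpha$ with $\alpha^2\ne1$. It supplies both the decomposed generic prime and the scalar element required by the ordinary lifting theorem [MT, Theorem 1.3].

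So $V_i'$, and therefore $V_i$, is automorphic over $F'$. A finite order twist of $V_i$ is then an ordinary automorphic lift of $\bar\rho_i|_{G_{F'}}$.

Since $L$ is Galois over $\mathbb Q$ and linearly disjoint from $H$, condition (ii) persists over $F'$. By the Chebotarev density theorem, so does (iii). Apply Theorem D over $F'$, and descend its last two assertions by §2.1. ∎

### Constituents of compatible systems

**Lemma 8.1.** *Let $\{r_\lambda\}$ be a regular weakly compatible system over a CM field $F$. Suppose there is a prime $\ell$, split completely in $F$ and below no bad place, such that at each $v\mid\ell$ no ratio of Frobenius eigenvalues equals $\ell$. Then for a density one set of $p$ and all $\lambda\mid p$, every irreducible constituent of $r_\lambda$ satisfies (i)–(iii).*

*Proof.* For large $p$, the constituents are Fontaine–Laffaille up to twist, so (i) holds [BLGGT, Lemma 1.4.3]. Condition (ii) holds for a density one set of $p$ by [BLGGT, Proposition 5.3.2]. Finally, the finitely many algebraic numbers $\alpha-\ell\beta$ are nonzero. They are units at almost all $\lambda$, which gives (iii). ∎

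For such a $\lambda$, write $r_\lambda=\bigoplus_{a=1}^sr_a$ with each $r_a$ irreducible. By Theorem C, all the $r_a$ are automorphic and still irreducible over one Galois CM extension $F'/F$.

Brauer's theorem gives
$$1=\sum_jc_j\operatorname{Ind}_{F_j}^F\psi_j\tag{8.1}$$
as characters of $\operatorname{Gal}(F'/F)$, with $c_j\in\mathbb Z$, each $F'/F_j$ soluble, and each $\psi_j$ of dimension one. By soluble descent, $r_a|_{G_{F_j}}\cong r_\iota(\pi_{a,j})$ with $\pi_{a,j}$ RAC.

### Proof of Theorem B

Purity gives the hypothesis of Lemma 8.1, and so the first assertion. Choose $\iota$ to induce the given complex embedding of the coefficient field. By (8.1), the partial L-function of $\mathcal R$ is a product of integer powers of shifted standard L-functions of the $\pi_{a,j}\otimes\psi_j$. Each of these is meromorphic and has a functional equation. ∎

### Proof of Theorem A

By the main theorem of [AHTW1] and its corollary, the $r_\iota(\pi)$ form a regular weakly compatible system. The unramified components of $\pi$ are generic, so Lemma 8.1 applies. Take $p$ in the resulting set, and write $r=r_\iota(\pi)=\bigoplus_{a=1}^sr_a$ as above. We show that $s=1$ by the Rankin–Selberg argument of [BLGGT, §5.5].

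By Clozel's purity lemma, $\pi$ has an integer motivic weight $w$, with $|\iota\det r(\mathrm{Frob}_v)|=q_v^{nw/2}$. Likewise the $\pi_{a,j}$ have integer weights $w_a$. The Jacquet–Shalika bound puts the absolute values of the Frobenius eigenvalues of $r$ strictly between $q_v^{(w-1)/2}$ and $q_v^{(w+1)/2}$. Taking determinants on $r_a$ gives $|w_a-w|<1$. So $w_a=w$.

By (8.1), for a large finite set $S$,
$$L^S(z,\pi\times\pi^\vee)=\prod_{a,b,j}L^S\big(z,(\pi_{a,j}\otimes\psi_j)\times\pi_{b,j}^\vee\big)^{c_j}.$$
The left side has a simple pole at $z=1$. Since the weights agree, the theorems of Jacquet–Shalika and Shahidi apply to each factor on the right. It has a simple pole at $z=1$ if $\pi_{a,j}\otimes\psi_j\cong\pi_{b,j}$, and is finite and nonzero there otherwise.

The representations $r_a|_{G_{F'}}$ are irreducible, and regularity makes them pairwise non-isomorphic. So a pole occurs exactly when $a=b$ and $\psi_j=1$. Pairing (8.1) with the trivial character gives $\sum_{\psi_j=1}c_j=1$. The right side therefore has a pole of order $s$, and $s=1$. This proves (1).

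Now Theorem C applies to $r$ itself. It gives (3), and genericity at every finite place. Compatibility up to semisimplification is known [Va, AHTW1], so §2.1 gives (2). ∎
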